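\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\tH}{\mathrm{Homeo}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\fl}{\operatorname{fill}}
\newcommand{\inte}{\operatorname{int}}
\title{A local to global argument on open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the connected manifolds $M$ without boundary for which Thurston's theorem holds, that is, for which $\B\tH^\delta(M)\to\B\tH(M)$ is acyclic. They are all manifolds except the surfaces of infinite type. In dimensions at least $3$ there is no assumption on the ends of $M$. The proof cuts $M$ along cocores of handles, using resolutions whose contractibility survives infinite products. As a consequence, $\tH_0(M)$ is boundedly acyclic and uniformly perfect for every manifold of dimension at least $3$.
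\end{abstract}
\maketitle

\section{Introduction}
To glue local information on a compact manifold, one may subdivide as finely as one likes. On an open manifold, infinitely many gluing problems have to be solved at once. Homology does not commute with infinite products, so the solutions can be combined only if their sizes are bounded in advance. We show that such bounds exist for homeomorphism groups in dimensions at least $3$, and that they fail in dimension $2$. Manifolds are topological, Hausdorff and second countable. Except for compact pieces, they have no boundary.

\subsection{Thurston's theorem on open manifolds}
Give $\tH(M)$ the compact-open topology, let $\tH_0(M)$ be the path component of the identity, and let $\delta$ indicate the discrete topology. Thurston \cite{Th} proved that
\[
\eta\colon \B\tH^\delta(M)\to\B\tH(M)
\]
is a homology isomorphism when $M$ is compact. McDuff \cite{McD}, following Segal \cite{Se}, proved that $\eta$ is \emph{acyclic}, meaning that its homotopy fiber has the homology of a point, when $M$ is the interior of a compact manifold. Nariman \cite{Na} gave a proof without foliations for compact oriented manifolds of dimension at most $3$. To our knowledge McDuff's hypothesis is still the most general one in the literature; see the account in \cite[\S1.1]{FMN}. It excludes the Whitehead manifold, infinite connected sums of tori, and complements of Cantor sets. We remove it wherever it can be removed.

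\begin{thm}\label{Main}
For a connected manifold $M$, the map $\eta$ is acyclic if and only if $M$ is not a surface of infinite type. More precisely:
\begin{enumerate}
\item[(i)] If $\dim M\geq3$, then $\eta$ is acyclic, whether or not $M$ is connected.
\item[(ii)] If $M$ is a connected surface of infinite type, then $\tH_0(M)$ is not perfect. For a suitable connected open set $M\subset S^2$, the map $\eta$ is not even injective on $H_1(-;\bZ)$.
\end{enumerate}
\end{thm}

The connected manifolds not covered by (i) and (ii) fall under McDuff's theorem.

\subsection{On the bounded cohomology of $\tH_0(M)$}
Applied to disjoint unions, Theorem \ref{Main} gives new information about closed manifolds as well.

\begin{cor}\label{bac}
Let $M$ be a manifold of dimension $n\geq3$. Then $H^k_b(\tH_0^\delta(M);\bR)=0$ for all $k>0$, and every element of $\tH_0(M)$ is a product of at most $c(n)$ commutators. The same holds for the group of homeomorphisms isotopic to the identity with compact support.
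\end{cor}

The vanishing was known for $\bR^n$ \cite{FMN}, for $S^n$ with $n\geq4$ \cite{Zh}, in low degrees for spheres and certain $3$-manifolds \cite{MN}, and for compactly supported groups of products with $\bR$ \cite{MM,MN}. Uniform perfectness was known for diffeomorphism groups of closed manifolds of dimension other than $2$ and $4$ \cite{BIP,Ts1,Ts2}. It fails for closed orientable surfaces of positive genus \cite{BHW}.

\subsection{Outline}
In Section \ref{red} we reduce part (i) to a statement about infinite products. In Section \ref{arcs} we prove a disjunction result for families of arcs. In Section \ref{cocores} we use it to extend families of cocores. In Section \ref{resol} we compare a discrete and a topological resolution and finish part (i). Section \ref{surf} treats surfaces.

The comparison of resolutions is the method of \cite{Na}. Cutting an end along a sparse sequence of shells appears in \cite{Se,McD,FMN}. Proposition \ref{straight} is modeled on the multiple disjunction theorem of Goodwillie and Klein \cite{GK}. We cannot use that theorem, since we need the topological category and codimension $2$. Performing all finger moves first is an idea found in \cite{Q1}, and finger moves are used for uniform perfectness in \cite{BIP,Ts1}. Proposition \ref{base} extends the displacement trick of \cite{BIP} to higher degrees. Section \ref{surf} combines the quasimorphisms of \cite{BHW} with the infinite product argument of Domat \cite{Do}.

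\section{Reducing to infinite products}\label{red}
For a topological group $\Gamma$, we take $\B\Gamma$ to be $\B|S_\bullet\Gamma|$, as in \cite{Na}. The homotopy fiber of $\B\Gamma^\delta\to\B\Gamma$ is then the Kan complex $\overline{\B\Gamma}=S_\bullet\Gamma/\Gamma^\delta$, where $\Gamma^\delta$ acts on the right. It has one vertex, and its fundamental group is an extension of $\Gamma_0^\delta$ by the abelian group $\pi_1\Gamma$.

Let $G=G(N)$ be the group of homeomorphisms of $N$ that are isotopic to the identity with compact support. A map from a compact polyhedron to $G$ is always continuous with supports in one compact set. For such maps, ``near $P$'' means on a neighborhood of $P$ that is independent of the parameter. Put
\[
F(N)=S_\bullet G/G^\delta .
\]
For $U\subset N$ open, $F(U)$ is the subcomplex of simplices supported in $U$, and $F(U\sqcup V)=F(U)\times F(V)$. The theorem of Thurston and McDuff \cite[\S2]{McD} says that $F(N)$ is acyclic when $N$ is the interior of a compact manifold. We use it in Proposition \ref{base}. Our goal is the following.

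\begin{thm}\label{main}
Let $n\geq3$. For any countable collection of $n$-manifolds $N_\alpha$, the product $\prod_\alpha F(N_\alpha)$ is acyclic.
\end{thm}

The idea is to induct on the degree and to cut each $N_\alpha$ along cocores until only handles of index less than $n/2$ are left. As in \cite{Na}, a cut is justified by a resolution by disjoint, or here transverse, copies of the cocores. The usual proof that such a resolution is contractible subdivides the parameter space, and the subdivision depends on $\alpha$. The main work is to merge its pieces again.

\begin{defn}
A \emph{box} in $\bR^d$ is a product of compact intervals, some of which may be points. A \emph{grid} is a subdivision into boxes, called cells, by hyperplanes $x_i=\text{const}$. We always assume that the boxes under discussion are unions of cells. A \emph{foliated product} over $K=D_1\cup\dots\cup D_r$, where the $D_i$ are boxes, is a collection of maps $f^i\colon D_i\to\Gamma$ such that $(f^i_b)^{-1}f^j_b$ is constant on each $D_i\cap D_j$.
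\end{defn}

A foliated product defines a map $\bigcup_iS_\bullet D_i\to\overline{\B\Gamma}$. Every homology class comes from one of these, because every finite simplicial complex has a cubical subdivision that is a subcomplex of a cube.

We use the following standard facts about topological manifolds.
\begin{enumerate}
\item[(T1)] \emph{Isotopy extension} \cite{EK}, \cite[6.5]{Si}. Let $P\subset N$ be closed. Let $u_b$ be a family, over a box, of open embeddings of a neighborhood of $P$. Suppose that one $u_{b_0}$ is the inclusion, and that all are the inclusion near the complement in $P$ of a compact set. Then there is a family $h_b\in G$ with $h_{b_0}=1$ and $h_b=u_b$ near $P$.
\item[(T2)] \emph{Small homeomorphisms} \cite[5.1]{EK}. Let $C$ be compact, $P$ closed and $U\supset P$ open. There are a neighborhood $V$ of $P$ and a continuous map $g\mapsto\bar g\in G(U)$, defined for $g$ supported in $C$ and close to $1$, with $\bar1=1$ and $\bar g=g$ on $V$. Moreover, if $C\subset V_1\cup V_2$ with $V_i$ open, every such $g$ close enough to $1$ is $g_2g_1$ with $g_i\in G(V_i)$.
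\item[(T3)] \emph{Transversality} \cite[Essay III]{KS}, \cite{Q2}. Let $Y$ have a product neighborhood $Y\times\bR^c$ and let $P$ be locally flat. After a small ambient isotopy, supported near the set where it is not yet so, $P$ has the form $T\times\bR^c$ near $Y$. Here $T\subset Y$ is locally flat of dimension $\dim P-c$, and empty if this is negative.
\item[(T4)] \emph{Transverse points.} For $q\geq2$, a germ at $0$ of a homeomorphism of the pair $(\bR^{2q},\bR^q)$ is isotopic, through such germs, to a product of coordinate reflections. For $q=2$ this follows from the uniqueness of normal bundles \cite[9.3]{FQ}. For $q\geq3$ it follows from the stable homeomorphism theorem in dimension $q$ and the fact that the germs fixing $\bR^q$ pointwise have two components \cite{RS}. Hence, if two $q$-manifolds are the coordinate planes of some chart, a local isotopy preserving the first makes the second a fiber of any given product neighborhood of the first.
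\item[(T5)] A compact locally flat $1$-manifold in a smooth manifold of dimension at least $3$ can be smoothed by an ambient isotopy, relative to where it is already smooth \cite{Mo,Gl}.
\item[(T6)] Every manifold has a handle decomposition, except possibly a $4$-manifold with a compact component \cite[Essay III]{KS}, \cite[8.2, 9.1]{FQ}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{Main}(i), assuming Theorem \ref{main}]
Take a foliated product over $K$ for $\Gamma=\tH(M)$, and normalize each $f^i$ to be the identity at one point of $D_i$. Choose an exhaustion by compact sets $M_1\subset\inte M_2\subset\cdots$ with frontiers $C_j$, and let $i(j)$ be $j$ modulo $r$. If the exhaustion grows fast enough, the tracks $\bigcup_bf^{i(j)}_b(C_j)$ have pairwise disjoint, locally finite open neighborhoods $V_j$.

By (T1) there are maps $h^j\colon D_{i(j)}\to G(V_j)$ that agree with $f^{i(j)}$ near $C_j$. Extend $h^j$ over $K$ by retracting onto $D_{i(j)}$; the extension is nullhomotopic. So left multiplication by $\prod_j(h^j)^{-1}$ changes the foliated product by a homotopy. Afterwards $f^i$ is the identity near $Q_i=\bigcup_{i(j)=i}C_j$.

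Let $X_i\subset\overline{\B\Gamma}$ consist of the simplices whose support misses $Q_i$. Any intersection of some of the $X_i$ is a product $\prod_\alpha F(N_\alpha)$, where the $N_\alpha$ are the relatively compact open sets between consecutive frontiers. These intersections are acyclic, so $\bigcup_iX_i$ is acyclic by Mayer--Vietoris. Our map factors through this union, so it is zero on reduced homology.
\end{proof}

\section{Moving arcs past submanifolds}\label{arcs}
Until Section \ref{surf} we assume $n\geq3$ and $2q\leq n$, so that $q\leq n-2$.

\subsection{Systems of submanifolds}
A \emph{sheet} in $N$ is a submanifold without boundary that is closed as a subset and has a product neighborhood. Two sheets are in \emph{general position} if they are disjoint, or if both have dimension $n/2$ and they meet in finitely many points, near each of which they are the coordinate planes of a chart.

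\begin{defn}
A \emph{mark} is a triple $(D_i,P_i,e_i)$ consisting of a box, a sheet and a map $e_i\colon D_i\to G$. Write $P_i(b)=e_i(b)P_i$. A finite collection of marks is a \emph{system} if the following conditions hold.
\begin{enumerate}
\item For $i\neq j$ and $b\in D_i\cap D_j$, the sheets $P_i(b)$ and $P_j(b)$ are in general position.
\item The finite set $P_i\cap e_i(b)^{-1}P_j(b)$, and the map $e_j(b)^{-1}e_i(b)$ near it, are independent of $b\in D_i\cap D_j$. Its points are the \emph{nodes} of $i$ with $j$.
\item The nodes of $i$ with different marks are distinct.
\end{enumerate}
A sheet $P_i$ may also carry finitely many \emph{reserved points}, which must not be nodes. To \emph{restrict} a system to a box, we intersect the domains with it, and declare the nodes with the marks that disappear to be reserved.
\end{defn}

Nodes and reserved points occur only when $2q=n$. Only the germ of $e_i$ along $P_i$ matters. If two maps have the same germs over a common sub-box, a retraction onto it lets us make them equal there, so marks can be glued.

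We often extend a homotopy from a subcomplex $K_0$ of a grid complex $K$. We always do so by pulling back along a retraction $K\times I\to K\times0\cup K_0\times I$ that maps $c\times I$ into itself for every cell $c$. This preserves all the conditions that we impose over subcomplexes, and we call it \emph{homotopy extension}.

\begin{lem}\label{triv}
Suppose all domains of a system lie in a box $D$ and contain a point $v$. Then there is $h\colon D\to G$ with $h_v=1$ and $e_i(b)=h_be_i(v)$ near $P_i$, for all $i$ and all $b\in D_i$.
\end{lem}
\begin{proof}
Let $J$ be a set of indices and $D_J=\bigcap_{i\in J}D_i$, with $D_\emptyset=D$. By condition (2), the maps $e_i(b)e_i(v)^{-1}$ for $i\in J$ combine to a family of embeddings of a neighborhood of $\bigcup_{i\in J}P_i(v)$. So (T1) gives a solution $h^J$ for these marks over $D_J$. We construct $h$ on $D_J$ by downward induction on $J$. It is already defined on $X=\bigcup_{J'\supsetneq J}D_{J'}$, where $(h^J)^{-1}h$ is the identity near these sheets. The set $X$ is star-shaped about $v$, so it is a retract of $D_J$. Use the retraction to extend $(h^J)^{-1}h$.
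\end{proof}

A \emph{staircase} is a finite union of boxes that have the same least vertex, possibly after reversing some coordinates. A \emph{corner} of a cell $c$ of positive dimension is the union $\Lambda$ of the facets that miss a given vertex $v$. A corner is a staircase of dimension $\dim c-1$, and every face of $c$ either contains $v$ or lies in $\Lambda$.

\begin{lem}\label{expand}
If a box $D$ meets a staircase $X$, then $X$ is obtained from $X\cap D$ by successively attaching cells along corners.
\end{lem}
\begin{proof}
Rescale the grid to the integer lattice. A staircase grows to any larger one with the same least vertex $a$: add the missing lattice points $x$ in order of $\sum x_j$. The point $x$ brings the cell $\prod_j[\max(x_j-1,a_j),x_j]$, attached along the corner opposite $x$.

Now $X\cap D$ is a staircase with some least vertex $a$, so it grows to $X\cap\{x\geq a\}$. To lower $a_j$ by one, let $S$ be the slice $x_j=a_j$ of this set. Attach $S\times[a_j-1,a_j]$ by the same procedure with the $j$th coordinate reversed. The result is a staircase with the new least vertex. Grow it again, and repeat.
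\end{proof}

\subsection{Straightening a family of arcs}
The next two propositions are proved together.

\begin{prop}\label{straight}
Let $X$ be a staircase. Let $Q_1,\dots,Q_r$ be $q$-sheets, called obstacles, that are pairwise in general position and have no triple points, and let $D_1,\dots,D_r$ be boxes. Let $\gamma\cong\bR$ be a sheet meeting each $Q_i$ in a compact set. Call $e\colon X\to G$ \emph{admissible} if $e_b(\gamma)\cap Q_i=\emptyset$ for all $b\in X\cap D_i$. Then every admissible map is homotopic, through admissible maps, to a constant $g$ such that $g(\gamma)$ misses all the obstacles.
\end{prop}

Consider a system with two distinguished marks $a$ and $j$, in which all the other sheets have dimension $q$. Let $g_a,g_j\in G$, $Q_a=g_aP_a$ and $Q_j=g_jP_j$. Let $\delta$ be an arc from $Q_a$ to $Q_j$ whose interior is a sheet in $N\setminus(Q_a\cup Q_j)$ and whose endpoints do not correspond to nodes. A \emph{carrier} of $\delta$ over $X\subset D_a\cap D_j$ is a map $h\colon X\to G$ such that
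\begin{itemize}
\item $e_a(b)=h_bg_a$ near $P_a$, and $e_j(b)=h_bg_j$ near $P_j$;
\item $h_b(\delta)$ misses $P_i(b)$ whenever $i\neq a,j$ and $b\in D_i$.
\end{itemize}

\begin{prop}\label{carry}
A carrier over a corner of a cell $c\subset D_a\cap D_j$ extends over $c$. Hence, by Lemma \ref{expand}, a carrier over a nonempty sub-box extends over $D_a\cap D_j$.
\end{prop}

\begin{proof}[Proof of Propositions \ref{straight} and \ref{carry}]
We induct on $m$, the dimension of $X$ or of $c$. For $m=0$, Proposition \ref{straight} is (T3). Assume it in dimensions less than $m$.

\smallskip\noindent\textbf{Step 1: carriers.}
Let $h$ be a carrier over the corner $\Lambda$ opposite $v$. Marks whose domains miss $v$ impose no condition on $c\setminus\Lambda$, so we discard them. By Lemma \ref{triv}, after left multiplication by a map $c\to G$, all the remaining marks are constant. The germ of $h_b$ along $Q_a\cup Q_j$ is then independent of $b$. So, for fixed $b_0\in\Lambda$, the map $h_bh_{b_0}^{-1}$ takes values in $G(N')$, where $N'=N\setminus(P_a(v)\cup P_j(v))$.

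This map is admissible for the interior of $h_{b_0}(\delta)$ and the obstacles $P_i(v)\cap N'$. Since $\dim\Lambda<m$, it is admissibly homotopic to a constant for which the line misses every obstacle. That constant extends over $c$. Homotopy extension, applied to the reversed homotopy, gives the required extension of $h$.

\smallskip\noindent\textbf{Step 2: auxiliary obstacles.}
Now let $\dim X=m$. It suffices to take one obstacle $Q=Q_1$ with $X\cap D_1\neq\emptyset$, and to deform $e$ so that it misses $Q$ over all of $X$. Indeed, we can then enlarge $D_1$, treat the next obstacle, and finally contract $X$ and apply (T3).

By (T4), $Q$ has a product neighborhood $Q\times\bR^{n-q}$ that the other obstacles meet in fibers. Choose it so thin that the sets $Q^x=Q\times\{x\}$ are closed in $N$ and $\gamma$ meets it only over a compact part of $Q$. We claim that, after an admissible homotopy, each cell $c$ of a fine grid has a label $x_c$ with
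\[
e_b(\gamma)\cap Q^{x_c}=\emptyset\qquad\text{for all }b\in c.
\]

Color the cells so that distinct cells of the same color are disjoint. The number of colors can be taken independent of the mesh. To each color assign a copy $Q^x$ and a neighborhood $U$ of it, these neighborhoods being pairwise disjoint. For a cell $c$ pick $b_c\in c$ and put $g_b=e_be_{b_c}^{-1}$. Apply (T2) with the pair $(Q^x,U)$ of the color of $c$. Over $c$, the lines $\bar g_b^{-1}e_b(\gamma)$ all agree near $Q^x$, so one small isotopy supported in $U$ pushes them all off $Q^x$.

Contracting $c$ to $b_c$ turns this change into a homotopy, which we damp out in a small neighborhood of $c$. Cells of one color do not interfere, and different colors have disjoint supports. For a fine grid the whole homotopy is small, and therefore admissible. This proves the claim.

Perturb the labels so that $0$ and the $x_c$ are distinct, with no three on a line. Add each $Q^{x_c}$ to the obstacles, with domain $c$.

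\smallskip\noindent\textbf{Step 3: one cell at a time.}
Build $X$ from $X\cap D_1$ as in Lemma \ref{expand}. Suppose $e$ misses $Q$ over the part $R$ built so far, and let the next cell $c$ meet $R$ in the corner $\Lambda$. All homotopies below are defined over $\Lambda$ or $c$ and continued by homotopy extension. Put $Q'=Q^{x_c}$ and $Y=Q\times[0,x_c]$. By the induction hypothesis, we may assume that $e$ is constant on $\Lambda$ and that the resulting line $\gamma_0$ misses all obstacles. By (T3) we may assume that $\gamma_0\cap Y$ is finite.

If $\gamma_0\cap Y\neq\emptyset$, choose a segment $\delta\subset Y$, in a fiber, that runs from $\gamma_0$ to $Q'$ and otherwise misses $\gamma_0$. It misses every obstacle except $Q'$. Consider the system over $c$ formed by $(c,\gamma,e)$ and the constant obstacles other than $Q$. The identity is a carrier of $\delta$ over $\Lambda$, and by Step 1 it extends to a carrier $h$ over $c$.

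Let $\beta_t$ be an isotopy, supported in a very thin neighborhood of $\delta$, that slides the point of $\gamma_0$ along $\delta$ and off the edge $Q'$ of $Y$. The homotopy $h_b\beta_th_b^{-1}e_b$ respects all obstacles except $Q'$, including $Q$ over $\Lambda$. At $t=1$ it misses $Q'$ again, because $h_b$ preserves $Q'$. The new map is constant on $\Lambda$, and $\gamma_0\cap Y$ has one point fewer.

So we may assume $\gamma_0\cap Y=\emptyset$. Let $\psi_t$ be a compactly supported isotopy that preserves each fiber, is supported near $Y$, and carries $Q'$ to $Q$ over a large compact part of $Q$. It fixes $\gamma_0$ and preserves the other obstacles. Over $c$ use the homotopy $\psi_te_b$, and discard $Q'$. Now $e$ misses $Q$ over $R\cup c$.
\end{proof}

\section{Extending families of cocores}\label{cocores}
\subsection{Finger moves}
\begin{defn}\label{finger}
Let $Q$ and $L$ be $q$-sheets in general position. Take a chart $\bR^n\subset N$ meeting $Q$ in $\bR^q\times0\times\{0\}$ and $L$ in $\bR^q\times0\times\{1\}$. Put $U=[-2,2]^n$ and $\delta=0\times[0,1]$. A \emph{finger move} replaces $Q$ by $\beta_1(Q)$, where $\beta_t$ is an isotopy supported in $U$ and $\beta_1(Q)$ is in general position with $L$. Two sheets are \emph{equivalent} if they differ by a compactly supported isotopy that preserves $L$.
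\end{defn}

Examples are a crossing change when $2q+1=n$, and the birth of two intersection points when $2q=n$.

\begin{lem}\label{confluence}
Let $Q'$ and $Q''$ be $q$-sheets, each in general position with $L$, such that $Q''=g(Q')$ for some $g\in G$. They become equivalent after finitely many finger moves on each. The cubes $U$ can be chosen to miss given finite subsets of $Q'$ and $Q''$.
\end{lem}
\begin{proof}
\textbf{Step 1: moves commute.}
Suppose $q\geq1$. Isotopies preserving $Q$ and $L$ shrink $U$ into any neighborhood of $\delta$. Since $n\geq3$, such isotopies also move $\delta$ off a second such arc and off a finite set. Conjugating $\beta_t$ by them does not change the equivalence class of the result. Hence any two finger moves on $Q$ can be made disjoint, and then each can be performed after the other, with the same outcome.

By induction, two classes joined by a zig-zag of finger moves have a common descendant. It remains to find a zig-zag. When $q=0$, the construction below uses no moves.

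\smallskip\noindent\textbf{Step 2: reduction to one chart.}
Suppose $g\in G(V_1\cup V_2)$. Subdivide an isotopy from $1$ to $g$ and perturb the intermediate sheets into general position. This reduces us to the case that $g$ is close to $1$, so that $g=g_2g_1$ with $g_i\in G(V_i)$ by (T2). The sheet $g_1(Q')=g_2^{-1}(Q'')$ is in general position with $L$ outside a compact subset of $V_1\cap V_2$. By (T3), an element of $G(V_1\cap V_2)$ corrects it.

By induction on the size of a finite cover, we may therefore assume that $g\in G(V)$, where $V$ is a chart that either misses $L$ or meets it in a coordinate plane. In the first case $Q'$ and $Q''$ are equivalent.

\smallskip\noindent\textbf{Step 3: sweeping $L$ aside.}
In the second case use coordinates $(y,s,w)\in\bR^q\times\bR\times\bR^{n-q-1}$ with $L=\{s=0,\,w=0\}$. Let $\mu(y)$ be a smooth bump function that is positive on a large ball, whose boundary sphere in $L$ misses $Q'$. Let $L_t$ be $L$ with this plane replaced by $\{s=t\mu(y),\,w=0\}$, and write $L_t=\phi_t(L)$ for a smooth isotopy $\phi_t$ of $V$ with compact support. Choose $\mu$ so large that $L_1$ misses a ball containing the support of $g$.

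After a small isotopy supported away from $L$ and this ball, both $Q'$ and $Q''$ are in general position with $L_1$. The sheets $\phi_1^{-1}Q'$ and $\phi_1^{-1}Q''$ differ by a homeomorphism supported in a ball that misses $L$. They are equivalent by the Alexander trick. So it suffices to join $Q$ to $\phi_1^{-1}Q$ by a zig-zag, for $Q=Q'$ and $Q=Q''$.

Let $Y$ be the $(q+1)$-dimensional region swept out between $L$ and $L_1$. Apply (T4) at the points of $Q\cap(L\cup L_1)$, then (T3) along $Y$, then (T5) inside $Y$. These isotopies preserve $L$ and $L_1$. Afterwards $Q=T\times\bR^{n-q-1}$ near $Y$, where $T\subset Y$ is a compact smooth manifold of dimension $2q+1-n\leq1$, and $t$ is a Morse function on $T$ with distinct critical values. If $\dim T=0$ we count every point as critical.

Between critical values, smooth isotopy extension shows that the class of $\phi_t^{-1}Q$ is constant. At a critical value there is a crossing change, a birth or a death. Each of these is a finger move or the inverse of one.
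\end{proof}

\subsection{Moves of systems}
Let $A$ be a finite disjoint union of copies of $\bR^q$. Fix an open embedding $A\times\bR^{n-q}\subset N$ such that $A\times C$ is closed in $N$ for every compact $C$. From now on the sheets of a system are $P_i=A_{x_i}=A\times\{x_i\}$, with pairwise distinct \emph{labels} $x_i$.

\begin{defn}\label{moves}
A homotopy $(e^t_i)$ of a system is an \emph{isotopy} if it is a system with domains $D_i\times I$. It is a \emph{finger move of $a$ through $j$} if the following conditions hold.
\begin{enumerate}
\item It becomes an isotopy when either $a$ or $j$ is omitted.
\item Over $D_a\cap D_j\neq\emptyset$ we have $e_a^t=h\beta_th^{-1}e_a$, and the other marks are stationary. Here $(U,\delta,\beta_t)$ is a finger move of $Q_a=g_aP_a$ through $Q_j=g_jP_j$, and $h$ is a carrier of $\delta$. The cube $U$ contains no node or reserved point of $a$ or $j$, and $h_b(U)$ misses the other sheets.
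\end{enumerate}
A \emph{move} is an isotopy or a finger move.
\end{defn}

The result of a move is a system. If we omit marks or shrink domains, a move remains a move. The converse is the reason for Section \ref{arcs}.

\begin{lem}\label{extend}
Every move of the restriction of a system to a box $S$ extends to a move of the whole system.
\end{lem}
\begin{proof}
For isotopies this is homotopy extension. For a finger move, extend $h$ to a carrier over $D=D_a\cap D_j$ by Proposition \ref{carry}. Since $U$ contains no nodes, the image under $h_b$ of $\delta\cup(U\cap(Q_a\cup Q_j))$ misses the other sheets. So does the image of a neighborhood $V$ of this set.

There is an isotopy $\kappa_s$, equal to the identity near $Q_a\cup Q_j$, with $\kappa_s(U)\subset U$ and $\kappa_1(U)\subset V$. To construct it, squeeze the middle coordinates towards $0$, then the last coordinate towards $[0,1]$, and then the region between the two planes towards $\delta$. Choose $\lambda\colon D\to[0,1]$ that is $0$ on $D\cap S$ and is $1$ outside a neighborhood on which $h_b(U)$ still misses the other sheets. Replace $h_b$ by $h_b\kappa_{\lambda(b)}$. Now $h_b(U)$ misses the other sheets for all $b\in D$. The formula in (2) defines the move over $S\cup D$, and homotopy extension defines it everywhere.
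\end{proof}

\begin{prop}\label{cone}
Consider a system whose domains lie in a box $D$. After finitely many moves,
\begin{enumerate}
\item[(a)] one can add a new mark with domain $D$;
\item[(b)] one can extend all the marks over $D$.
\end{enumerate}
In both cases the result is a system.
\end{prop}
\begin{proof}
We induct on $m=\dim D$. For $m=0$, part (a) is (T3) and part (b) is vacuous. By Lemma \ref{extend}, we may apply the proposition to a restriction of a system and perform the moves on the whole system.

\smallskip\noindent\textbf{Claim:} \emph{Suppose a system has marks $e'$ and $e''$ with domains $B'$ and $B''$, that $B=B'\cup B''$ is a box, and that $S=B'\cap B''$ is a facet of $B''$ of dimension less than $m$. Omit $e''$. Then, after moves, $e'$ extends over $B$.}

\smallskip\noindent\emph{Proof of the claim.}
By Lemma \ref{extend} we may restrict to $B$. Apply (b) to the restriction to $S$, including $e''$, and then apply Lemma \ref{triv}. After moves, there are $h\colon S\to G$ and constants $g_i$ such that $e_i=hg_i$ near $P_i$ over $D_i\cap S$. The sheets $Q_i=g_iP_i$ are in general position, and their intersection points are distinct and not reserved.

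Let $Q'$ and $Q''$ be the sheets belonging to $e'$ and $e''$, and let $L$ be the union of the others. Let $Z\subset L$ be the finite set of double points and reserved points of $L$. It misses $Q'\cup Q''$. It accounts for every node between marks other than $e'$ and $e''$ that involves a sheet of $L$. From now on we treat separately the system over $B'$ without $e''$, and the system over $B''$ without $e'$.

We first give $e''$ the label $x'$ of $e'$. Take an isotopy $\theta_s$ of $\bR^{n-q}$ that carries $x'$ to the label $x''$ along a path avoiding the other labels. Put $\Theta(y,x)=(y,\theta_{\lambda(y)}x)$, where $\lambda\colon A\to[0,1]$ has compact support and equals $1$ on a very large compact set. Replace $e''$ by $e''\Theta$, regarded as a mark with sheet $A_{x'}$. This changes its sheets only far out, where they meet nothing.

Now $Q''=k_1(Q')$ for an isotopy $k_t$ in $G$ with $k_0=1$. Since $Q'$ has codimension at least $2$, we can push the paths $k_t^{-1}(Z)$ off $Q'$ without changing $k_0$ and $k_1$. By (T1), the sheets $Q'$ and $Q''$ then differ by an element of $G(N\setminus Z)$.

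Apply Lemma \ref{confluence} in $N\setminus Z$, avoiding reserved points. Conjugation by $h$ turns its finger moves into moves over $S$ that change only $e'$, or only $e''$. Extend the former over $B'$ and the latter over $B''$ by Lemma \ref{extend}. The other marks are stationary over $S$, so with $e''$ omitted these are moves over $B$.

We have arranged that $Q''=\psi_1(Q')$, where $\psi_t$ is an isotopy that preserves each sheet of $L$ and is the identity near $Z$. Composing with an isotopy that preserves $Q''$ and is supported off $L$, we may assume that $\psi_1$ takes no reserved point of $Q'$ to one of $Q''$. The element $(g'')^{-1}\psi_1g'$ preserves $A_{x'}$. After multiplying $e''$ on the right by it, we have $g''=\psi_1g'$.

By an isotopy, make the system over $B''$ independent of the normal coordinate $t$ on a collar $S\times[0,1]$. For each sheet $Q_j$ of $L$ put $\rho_{j,t}=g_j^{-1}\psi_tg_j$. This preserves $P_j$ and is the identity near $g_j^{-1}(Z)$. Hence replacing $e_j$ over $B''$ by $e_j\rho_{j,\min(t,1)}$ is an isotopy of the system without $e''$.

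Extend $e'$ by $h\psi_tg'$ on the collar and by $e''$ beyond it. On the collar the $j$th mark is now $h\psi_tg_j$. So its nodes with the extended mark, and the transition maps near them, are the same over $B'$, over the collar, and over the rest of $B''$. A mark that misses $S$ meets only one of $B'$ and $B''$. Its nodes with the extended mark are distinct from all others by the choice of $\psi$. Thus we have a system. $\blacksquare$

\smallskip
To prove (a), take a fine grid on $D$ and color its top cells as in Section \ref{arcs}. Assign to the colors pairwise disjoint balls of unused labels. By Lemma \ref{triv}, applied near each point of $D$, the system is trivialized over each cell $c$ by a map $h_b$ that is close to $1$. Add a mark $b\mapsto h_bu_c$ with domain $c$ and with a new label near the center of the ball of its color. Here $u_c$ is a small homeomorphism that puts the new sheet in general position with the old ones, away from nodes and reserved points.

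Each new sheet stays in the product of $A$ with the ball of its color. So new marks with overlapping domains have disjoint sheets, and we have a system. Use the claim to merge the new marks into rows, the rows into layers, and so on. One mark with domain $D$ remains.

To prove (b), enlarge each domain to $D$ by adding boxes $B''$ as in the claim, one coordinate direction at a time. For each $B''$, add a mark over it by (a) and apply the claim.
\end{proof}

\section{Cutting manifolds along cocores}\label{resol}
We prove Theorem \ref{main} by induction on the degree. Call a space \emph{$k$-acyclic} if its reduced homology vanishes in degrees at most $k$. Fix $k\geq1$ and assume:
\begin{equation}\tag{$*$}
\text{every countable product $\textstyle\prod_\alpha F(N_\alpha)$ with $\dim N_\alpha=n$ is $(k-1)$-acyclic.}
\end{equation}
This is clear for $k=1$.

\subsection{The cocore resolution}
\begin{prop}\label{cut}
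Assume $(*)$. Let $A_\alpha\times\bR^{n-q}\subset N_\alpha$ be as in Section \ref{cocores}, and identify $A_\alpha$ with $A_\alpha\times0$. If $\prod_\alpha F(N_\alpha\setminus A_\alpha)$ is $k$-acyclic, then so is $\prod_\alpha F(N_\alpha)$.
\end{prop}
\begin{proof}
First consider one $N$. Let $T_p$ be the set of ordered systems of $p+1$ marks over a point, each mark taken up to its germ along its sheet. The stabilizer $G_\tau$ of $\tau\in T_p$ consists of the elements of $G$ that are the identity near the union $P_\tau$ of its sheets. Define semisimplicial simplicial sets
\[
X_p=(S_\bullet G\times T_p)/G^\delta=\coprod_{\text{orbits}}S_\bullet G/G_\tau^\delta,
\qquad
E_p=\coprod_{\text{orbits}}S_\bullet G/S_\bullet G_\tau .
\]
A simplex of $E_p$ is a family of germs of the form $b\mapsto h_b\tau$, and the face maps omit marks. There is an augmentation $X_\bullet\to F(N)$. The natural map $X_p\to E_p$ is a fiber bundle with fibers $F(N\setminus P_\tau)$.

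Now take the product of each of these objects over $\alpha$, keeping the notation. The fibers of $X_p\to E_p$ are $(k-1)$-acyclic by $(*)$, and for $p=0$ they are $k$-acyclic by hypothesis. So $H_j(E_p,X_p)=0$ for $j\leq k$, and $H_{k+1}(E_0,X_0)=0$. The spectral sequence of the realization gives $H_{k+1}(|E_\bullet|,|X_\bullet|)=0$. Hence
\[
H_k(|X_\bullet|)\to H_k(|E_\bullet|)
\]
is injective. It suffices to lift a given class $z\in H_k(\prod_\alpha F(N_\alpha))$ to a class of $|X_\bullet|$ that dies in $|E_\bullet|$.

Represent $z$ by foliated products over one $K=D_1\cup\dots\cup D_r$, and let $D$ be a box containing $K$. Systems with these domains, one for each $\alpha$, give maps $S_\bullet(D_{i_0}\cap\dots\cap D_{i_p})\to E_p$ for $i_0<\dots<i_p$. They therefore map the \v{C}ech complex of the cover, which is equivalent to $K$, to $|E_\bullet|$. Isotopic systems give homotopic maps. Call a mark \emph{flat} if $e_i(b)=f^i_bu_i$ with $u_i$ constant. Flat systems define a map to $|X_\bullet|$ that lifts $z$.

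\smallskip\noindent\textbf{Claim:} \emph{There is a flat system in which each $D_i$ occurs twice.}

\smallskip\noindent\emph{Proof of the claim.}
If $2q<n$ this follows from (T3), as disjointness is an open condition. Let $2q=n$. A sheet $P$ can be put in general position with each of finitely many sheets $R_1,\dots,R_l$ that it meets in compact sets, however the $R_j$ meet one another. Treat the $R_j$ in order, each time relative to a neighborhood of the earlier ones. After applying (T3) to $R_j$, slide the new intersection points within $R_j$ off the frontiers of all the sets $R_j\cap R_{j'}$, which are nowhere dense in $R_j$. Near each of these points, every $R_{j'}$ is then absent or, by invariance of domain, coincides with $R_j$. We can also avoid any finite set.

Choose the $u_i$ in order. Transport the earlier sheets to the $i$th copy of $N$ by the constants $(f^i)^{-1}f^j$, along all chains of one or two overlaps. Put $u_iA_{x_i}$ in general position with all these transports. Because chains of length two were included at the earlier stages, the earlier sheets whose domains meet $D_i$ intersect one another in finite sets. Avoid these sets and the existing nodes. $\blacksquare$

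\smallskip
Place the first copy of this system on the boxes $D_i\times\{0\}$ and the second on the boxes $D_i\times I$. Use the first copy to lift $z$. Apply Proposition \ref{cone}(a) to the restriction to $D\times\{1\}$, and extend the moves by Lemma \ref{extend}. The finger moves involve only marks of the second copy, so the first copy changes by an isotopy.

We obtain a system with domains $D_i\times\{0\}$, $D_i\times I$ and $D\times\{1\}$. The number of moves depends on $\alpha$, but these domains do not. Their union is contractible. So the map $K\to|E_\bullet|$ is nullhomotopic.
\end{proof}

\subsection{The case of handles of small index}
For a normalized integral chain $z$, let $\|z\|$ be its $\ell^1$-norm, and let $\fl(z)$ be the least norm of a chain with boundary $z$. A finite diagram made of boundedly many simplices of bounded dimension, with chains of bounded norm, has only finitely many possible isomorphism \emph{types}. The following is an integral counterpart of the uniform boundary condition of \cite{MM}.

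\begin{lem}\label{ubc}
Let $\mathcal X$ be a class of simplicial sets with one vertex whose countable products are $(k-1)$-acyclic. These products are $k$-acyclic if and only if $\fl(z)$ is bounded in terms of $\|z\|$ for all $k$-cycles $z$ in members of $\mathcal X$. In that case, the reduced chain complexes have contractions $s$ in degrees at most $k$ with uniformly bounded norms.
\end{lem}
\begin{proof}
Suppose that cycles $z_\alpha$ of bounded norm have $\fl(z_\alpha)\to\infty$. We may assume that they have one type. They are then the projections of one cycle in the product, and this cycle cannot bound.

Conversely, the projections of a cycle in $\prod_\alpha X_\alpha$ have fillings of bounded norm. Sort the indices by the type of the cycle together with its filling. Over each of the finitely many classes of indices, the fillings assemble to a filling in the partial product. By the K\"unneth theorem, $H_k$ of the whole product is the direct sum of the groups $H_k$ of the partial products.

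Finally, define $s(\rho)$ inductively, for each simplex $\rho$, as a smallest filling of $\rho-s\partial\rho$.
\end{proof}

\begin{prop}\label{base}
Assume $(*)$. If the $W_\alpha$ are compact $n$-dimensional handlebodies with handles of index less than $n/2$, then $\prod_\alpha F(\inte W_\alpha)$ is $k$-acyclic.
\end{prop}
\begin{proof}
Let $N=\inte W$ for one such $W$. For every compact $C\subset N$ there is $\tau\in G$ such that the sets $\tau^j(C)$, $j\in\bZ$, are pairwise disjoint. To see this, let $W_0\supset C$ be the complement of a collar. General position for the cores of the handles isotopes $W_0$ off itself. Precomposing with a shrinking of the collar gives $\tau$ and a larger copy $W_1$ with $\tau(W_1)\subset W_1\setminus W_0$.

We verify the condition of Lemma \ref{ubc}. Write $z\approx z'$ if $\fl(z-z')$ has a bound independent of $N$ and of the maps involved. By $(*)$ and Lemma \ref{ubc}, the map $\lambda=1-s\partial$ is a projection of $k$-chains onto $k$-cycles with uniformly bounded norm. Taking the disjoint union of all possible types, we get a finite simplicial set $R$ and a $k$-cycle $\zeta$ with the following property. For every $k$-simplex $\rho$, the cycle $\lambda(\pm\rho)$ equals $(x_{\pm\rho})_*\zeta$ for some $x_{\pm\rho}\colon R\to F(N)$.

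Write $[x]=x_*\zeta$. Maps $x$ and $y$ with disjoint supports have a product $xy$, and $G$ acts on $F(N)$ on the left. We have
\begin{equation}\label{add}
[xy]\approx[x]+[y],\qquad [\tau x]\approx[x]\quad(\tau\in G).
\end{equation}
The second relation comes from a path from $1$ to $\tau$. For the first, take any sequence of pairs $x_\alpha,y_\alpha$ supported in disjoint open sets $U_\alpha,V_\alpha$. By $(*)$ and the K\"unneth theorem, the difference of the two sides bounds in $\prod F(U_\alpha)\times\prod F(V_\alpha)$. Projecting this one filling gives a bound along the sequence.

\smallskip\noindent\textbf{Claim:} \emph{If $\fl([x_j]-[x_{j-1}])\leq a$ for $1\leq j\leq l$, then $[x_l]\approx[x_0]$, with a bound depending on $a$ but not on $l$.}

\smallskip\noindent\emph{Proof of the claim.}
Choose $\tau$ for a compact set containing the supports of all the $x_j$ and all the fillings. Put $y=\prod_{j=1}^l\tau^jx_j$ and $y'=\prod_{j=1}^l\tau^jx_{j-1}$. Sort the indices $j$ by the type of the $j$th filling together with its two maps from $R$. For each type, the product of the translated fillings is one filling of that type. The number of types is bounded, so \eqref{add} gives $[y]\approx[y']$.

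With $u=\prod_{j=1}^{l-1}\tau^jx_j$ we have $y=u\cdot\tau^lx_l$ and $y'=\tau x_0\cdot\tau u$. Applying \eqref{add} again gives $[u]+[x_l]\approx[x_0]+[u]$. $\blacksquare$

\smallskip
Let $z$ be a $k$-cycle in $F(N)$. By the theorem of Thurston and McDuff, $z=\partial\sum_{j=1}^l\pm\sigma_j$ for some $l$. Let $z_j$ be the boundary of the $j$th partial sum, so that $z_0=0$ and $z_l=z$. Choose $\tau$ for the supports of the maps $x_{\pm\rho}$, where $\rho$ runs over the faces of the $\sigma_j$. Choose distinct integers $\nu(\pm\rho,i)$. For a chain $w=\sum n_\rho\rho$ in these faces, put
\[
P(w)=\prod_\rho\prod_{i=1}^{|n_\rho|}\tau^{\nu(\pm\rho,i)}x_{\pm\rho},
\]
where the sign is that of $n_\rho$.

The products $P(w)$ and $P(w')$ share all but $\|w-w'\|$ factors. So \eqref{add} gives $[P(w)]-[P(w')]\approx\lambda(w-w')$, with a bound depending on $\|w-w'\|$. In particular
\[
[P(z_j)]-[P(z_{j-1})]\approx\pm\partial\sigma_j\approx0 .
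\]
By the claim, $[P(z)]\approx[P(0)]=0$. Finally $[P(z)]\approx\lambda(z)=z$, with a bound depending only on $\|z\|$.
\end{proof}

\subsection{Finishing Theorem \ref{main}}
\begin{proof}[Proof of Theorem \ref{main}]
Assume $(*)$. We show by induction on $j$ that $\prod_\alpha F(\inte W_\alpha)$ is $k$-acyclic whenever the $W_\alpha$ are compact handlebodies with handles of index at most $j$. For $2j<n$ this is Proposition \ref{base}.

For $2j\geq n$, attach the $j$-handles last and let $A_\alpha$ be the union of their open cocores. These have dimension $q=n-j\leq n/2$. The manifold $\inte W_\alpha\setminus A_\alpha$ is the interior of a handlebody with handles of index less than $j$. So Proposition \ref{cut} applies.

A cycle in $\prod_\alpha F(N_\alpha)$ has compact support in each $N_\alpha$. By (T6), this proves $k$-acyclicity when no $N_\alpha$ has a compact component. In general we may assume that each $N_\alpha$ has finitely many components. Apply Proposition \ref{cut} with $q=0$ to remove a point from each of them.
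\end{proof}

\begin{proof}[Proof of Corollary \ref{bac}]
The class of complexes $\overline{\B\tH(M)}$ with $\dim M=n$ is closed under countable products, which correspond to disjoint unions. By Theorem \ref{Main}(i) and Lemma \ref{ubc}, their reduced chain complexes have contractions that are bounded in each degree. Dualizing, their bounded cohomology vanishes in positive degrees. Bounded cohomology depends only on the fundamental group and ignores abelian normal subgroups \cite{Iv}. So the bounded cohomology of $\tH_0^\delta(M)$ vanishes as well.

Every product $\prod_\alpha\tH_0(M_\alpha)$ is a quotient of the fundamental group of an acyclic space, and hence is perfect. This gives the bound $c(n)$. For compact supports, use Theorem \ref{main} in the same way.
\end{proof}

\section{On surfaces of infinite type}\label{surf}
Let $H$ be the group of homeomorphisms of $T^2=\bR^2/\bZ^2$ that are isotopic to the identity by an isotopy that commutes with $-1$ and is supported away from the four fixed points of $-1$. It is normalized by $\mathrm{SL}_2(\bZ)$.

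\begin{lem}\label{qm}
Some homogeneous quasimorphism $\varphi$ on $\tH(T^2)$ is nonzero on $H$.
\end{lem}
\begin{proof}
We adapt the argument of \cite{BHW}. Their fine curve graph $\mathcal C^\dagger$ of $T^2$, taken with topological curves, is hyperbolic. It has an equivariant $1$-Lipschitz map $\pi$ to the Farey graph, on which $H$ acts trivially. An element of $\tH_0(T^2)$ acts hyperbolically on $\mathcal C^\dagger$ if its rotation set has nonempty interior \cite[Theorem 1.3]{BHMMW}.

Let $\chi$ be a continuous odd $1$-periodic function that vanishes near $0$ and $\frac12$ and has $\chi(\frac14)=1$. Let $f\in H$ be the composite of the shears $(x+\chi(y),y)$ and $(x,y+\chi(x))$. It has fixed points with rotation vectors $(0,0)$, $(1,0)$ and $(0,1)$. Rotation sets are convex \cite{MZ}, so $f$ is hyperbolic. Let $\ell$ be a quasi-axis of $f$. The set $\pi(\ell)$ is bounded.

For hyperbolic elements, write $g_1\sim g_2$ if arbitrarily long segments of an axis of $g_1$ can be translated, preserving orientation, into a fixed neighborhood of an axis of $g_2$. If $g_1$ and $g_2$ have no common endpoint and $g_1\not\sim g_2$, then the acting group has a homogeneous quasimorphism that is nonzero on $\langle g_1,g_2\rangle$ \cite[Propositions 2 and 5]{BF}.

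Take an Anosov matrix $a$ and put $f'=a^mfa^{-m}\in H$. The distance from $\pi(\ell)$ to $\pi(a^m\ell)$ tends to infinity with $m$, so for large $m$ the elements $f$ and $f'$ have no common endpoint. For $l$ large, $w=f^l(f')^l$ is then hyperbolic. In each period, geodesics along its axis pass within a distance $C$ of an $H$-translate of $\ell$ and of an $H$-translate of $a^m\ell$, where $C$ does not depend on $m$. So all long segments of these geodesics have projections whose diameter tends to infinity with $m$.

If $w\sim f^{\pm1}$, some such segments could be translated into a neighborhood of $\ell$ whose size does not depend on $m$. This is impossible for large $m$. Hence $w\not\sim f^{\pm1}$, and in particular $w$ and $f$ have no common endpoint.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}(ii)]
Choose $u\in H$ with $\varphi(u)\neq0$. It is the lift of a homeomorphism $\bar u$ of a four-holed sphere $\Sigma\subset T^2/\pm1$, and $\bar u$ is isotopic to the identity with support in $\inte\Sigma$. Let $\widetilde\Sigma\subset T^2$ be the double cover of $\Sigma$.

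A surface $M$ of infinite type contains a locally finite sequence of disjoint $\pi_1$-injective copies $\Sigma_j$ of $\Sigma$. Let $\Phi\in\tH_0(M)$ equal $\bar u^{\,j}$ on $\Sigma_j$ and the identity elsewhere. The cover of $M$ corresponding to $\pi_1(\widetilde\Sigma_j)$ is $\widetilde\Sigma$ with four open collars attached, that is, a torus with four punctures. Since $\pi_1M$ has trivial center, lifting isotopies to this cover and filling the punctures gives a homomorphism
\[
\rho_j\colon\tH_0(M)\to\tH(T^2).
\]

We have $\rho_j(\Phi)=u^jg_j$, where $g_j$ is supported in the four disks complementary to $\widetilde\Sigma$ and so commutes with $u$. Every power of $g_j$ is supported in one disk, and is therefore a commutator by the usual infinite repetition trick. Hence $\varphi(g_j)=0$ and
\[
\varphi(\rho_j(\Phi))=j\,\varphi(u).
\]
The defects of the quasimorphisms $\varphi\circ\rho_j$ are uniformly bounded. If $\Phi$ were a product of commutators, these values would be bounded too. So $\tH_0(M)$ is not perfect. It is a quotient of $\pi_1\overline{\B\tH(M)}$, so $\eta$ is not acyclic.

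For the last assertion, take a Cantor set $C\subset S^2$ and distinct points $p_i\in C$ converging to a further point. In small disjoint disks about the $p_i$, choose countable sets $E_i$ that miss $C$, such that $E_i\cup\{p_i\}$ is homeomorphic to the ordinal $\omega^i+1$ with top point $p_i$. Put $E=C\cup\bigcup_iE_i$ and $M=S^2\setminus E$.

Every homeomorphism of $M$ extends to $S^2$ and preserves $E$ and its perfect kernel $C$. It fixes each $p_i$, since $p_i$ is the only point of $C$ that is a limit of points of $E\setminus C$ of Cantor--Bendixson rank $i-1$ but not of rank $i$.

Choose the $\Sigma_j$ so that each of the four complementary disks of $\Sigma_j$ contains some $p_i$, and take the double cover of $S^2$ branched over four such points. Every homeomorphism of $M$ has two lifts to this torus. They differ by the commuting involution $-1$, so $\varphi$ takes the same value on both. We obtain quasimorphisms on all of $\tH(M)$, with uniformly bounded defects and with values $j\varphi(u)$ on $\Phi$. Thus $\Phi$ is nonzero in $H_1(\B\tH^\delta(M);\bZ)$. It dies in $H_1(\B\tH(M);\bZ)$ because it is isotopic to the identity.
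\end{proof}

\subsection{Further discussion}
Theorem \ref{Main}(i) does not extend to manifolds with boundary. If a $3$-manifold has infinitely many torus boundary components, then $\tH_0(M)$ surjects onto an infinite product of copies of $\tH_0(T^2)$, which is not perfect by Lemma \ref{qm}.

For surfaces we have decided when $\eta$ is acyclic. We have not decided when it is merely an isomorphism on integral homology, since the mapping class group may kill the classes constructed above.

\begin{quest}
For which surfaces of infinite type is $\eta$ an isomorphism on integral homology?
\end{quest}

\end{document}
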